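\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\newcommand{\defin}[1]{\emph{#1}}
\newcommand{\chicen}{\chi_{\mathrm{cen}}}
\newcommand{\chilin}{\chi_{\mathrm{lin}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\cost}{cost}

\title{\MakeUppercase{A tight bound for linear versus centred chromatic numbers}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A vertex colouring is \emph{centred} if each connected subgraph uses some colour exactly once, and is \emph{linear} if each path does. The fewest colours needed for a graph $G$ are its \emph{centred chromatic number} $\chicen(G)$, better known as treedepth, and its \emph{linear chromatic number} $\chilin(G)$. Bose et al.\ proved that $\chilin(G)\le k$ implies $\chicen(G)\in\tilde O(k^{10})$, and recent progress on the Excluded Grid Theorem lowers the exponent to $7$. Hodor and Micek gave examples with $\chicen(G)\in\Omega(k^2/\log k)$. We close this gap by proving that $\chilin(G)\le k$ implies $\chicen(G)\in O(k^2/\log k)$. We also show that such graphs have treewidth $O(k)$, which is again tight. The proofs use no grid minors. They rely instead on a method for routing a cycle through prescribed edges that loses only a constant factor in connectivity.
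\end{abstract}

\section{Introduction}

Consider a colouring of the vertices of a finite simple graph $G$. A \defin{centre} of a subgraph $H$ of $G$ is a vertex of $H$ whose colour occurs nowhere else in $H$. The colouring is \defin{centred} if all connected subgraphs of $G$ have centres, and \defin{linear} if all paths in $G$, induced or not, have centres. We write $\chicen(G)$ and $\chilin(G)$ for the least number of colours in a centred and in a linear colouring of $G$, respectively. Clearly $\chilin(G)\le\chicen(G)$.

The parameter $\chicen(G)$ coincides with the treedepth of $G$ \cite{sparsity}. Linear colourings were studied by Cheilaris and T\'oth \cite{ct}, as conflict-free colourings with respect to paths, and by Kun, O'Brien, Pilipczuk, and Sullivan \cite{kun}, who gave the first polynomial bound on $\chicen$ in terms of $\chilin$. Their exponent of $190$ was lowered to $19$ by Czerwi\'nski, Nadara, and Pilipczuk \cite{cnp}, and then to $10$ by Bose, Dujmovi\'c, Houdrouge, Javarsineh, and Morin \cite{bose}.

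\begin{thm}[\cite{bose}]\label{old}
If $\chilin(G)\le k$ then $\chicen(G)\in O(k^{10}\log^{O(1)}k)$.
\end{thm}

Hilaire, Krnc, Milani\v{c}, and Raymond \cite{hkmr} obtained the bound $O(k^2)$ for proper minor-closed classes, chordal graphs, and circular-arc graphs. Kun et al.\ had conjectured that $\chicen(G)\le2\chilin(G)$ always holds, but this was recently refuted by Hodor and Micek \cite{hm}.

\begin{thm}[\cite{hm}]\label{lower}
There are chordal graphs $G$ with $\chilin(G)\le k$ and $\chicen(G)\ge(\frac12-o(1))\,k^2/\log_2k$, as $k\to\infty$.
\end{thm}

Our objective is to show that Theorem~\ref{lower} gives the correct order of growth. To explain what this requires, we recall how Theorem~\ref{old} is proved.
\begin{enumerate}
\item Results of \cite{cnp,kun} on subcubic trees give $\chicen(G)\in O(k\cdot(\tw(G)+1))$, where $\tw$ denotes treewidth.
\item The main lemma of \cite{bose} shows that every square grid minor of $G$ has side length $O(k)$.
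\item The Excluded Grid Theorem of Chuzhoy and Tan \cite{chuzhoy} then gives $\tw(G)\in\tilde O(k^9)$.
\end{enumerate}
A recent preprint of Hajiaghayi \cite{haj} improves the last step to $\tilde O(k^6)$, and so yields $\chicen(G)\in\tilde O(k^7)$. As observed in \cite{bose}, even an optimal Excluded Grid Theorem would leave this argument with an exponent of $3$. Moreover, Step~1 cannot give anything better than $O(k^2)$, since the treewidth can be as large as $k-1$.

We replace these steps with the following lemma. For a family $\F$ of connected vertex sets, $\tau_\F(G)$ is the number of rounds needed to destroy every member of $\F$ if, in each round, we may delete one vertex from each component. (Section~\ref{prelim} has the formal definition.)

\begin{lem}\label{key}
Let $k,m\ge1$ be integers, let $G$ be a graph with $\chilin(G)\le k$, and let $\F$ be a family of connected sets in $G$ that does not have $m+1$ pairwise disjoint members. Then $\tau_\F(G)\in O(k+m^{10})$.
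\end{lem}

The case $m=1$ already extends the main lemma of \cite{bose} from grid minors to treewidth. Complete graphs show that the resulting bound is tight.

\begin{cor}\label{twcor}
For every graph $G$, $\tw(G)\in O(\chilin(G))$.
\end{cor}

The bound in Lemma~\ref{key} remains $O(k)$ for $m$ as large as $k^{1/10}$. This saves a further factor of $\log k$ and leads to our main result.

\begin{thm}\label{main}
Let $k\ge2$ and let $G$ be a graph with $\chilin(G)\le k$. Then
\[ \chicen(G)\in O(k^2/\log k)\enspace. \]
If $G$ has $n$ vertices, then also $\chicen(G)\in O(k+k\log n/\log k)$.
\end{thm}

By Theorems~\ref{lower} and~\ref{main}, the largest treedepth of a graph with a linear $k$-colouring is $\Theta(k^2/\log k)$, both in general and among chordal graphs. The second bound in Theorem~\ref{main} shows that a linear relationship does hold when $n$ is polynomial in $k$. Our constants are very large, and we have not tried to optimize them.

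\section{Preliminaries}\label{prelim}

We write $[n]:=\{1,\ldots,n\}$. For $S\subseteq V(G)$, $N_G(S)$ is the set of vertices outside $S$ that have a neighbour in $S$. A vertex set is \defin{connected} if it induces a non-empty connected subgraph. We identify edges and components with their vertex sets. Disjoint paths are vertex-disjoint, and a path is \defin{trivial} if it has one vertex. A set $X$ \defin{separates} $S$ from $Z$ if it meets every path from $S$ to $Z$. By Menger's Theorem, the minimum size of such a set equals the maximum number of disjoint paths from $S$ to $Z$. A multigraph is \defin{Eulerian} if it is connected and all its degrees are even.

For a set function $f$, let $f(A\mid B):=f(A\cup B)-f(B)$. The function is \defin{submodular} if $f(A\cup B)+f(A\cap B)\le f(A)+f(B)$ for all $A$ and $B$. A standard example is $S\mapsto|N_G(S)|$. If $f$ is monotone and submodular, then $f(A\mid B)$ does not increase when $B$ grows.

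A tree is \defin{subcubic} if its maximum degree is at most $3$. We need one earlier result on linear colourings.

\begin{thm}[{\cite[Theorem~4]{kun}}]\label{trees}
Every subcubic tree $T$ has $\chicen(T)\le(\log_23)\chilin(T)$.
\end{thm}

Let $\F$ be a family of connected sets in $G$. A set $U\subseteq V(G)$ is \defin{heavy} if it contains a member of $\F$, and $\nu_\F(U)$ is the maximum number of disjoint members contained in $U$. Define
\[
\tau_\F(U):=\begin{cases}
0&\text{if $U$ is not heavy,}\\
1+\min_{v\in U}\tau_\F(U\setminus\{v\})&\text{if $U$ is heavy and connected,}\\
\max\{\tau_\F(C):\text{$C$ is a component of $G[U]$}\}&\text{otherwise.}
\end{cases}
\]
We omit $\F$ when it is clear and write $G$ in place of $V(G)$. If $\F$ consists of the singletons from a set $S$, we write $\tau_S$. This is the focused treedepth studied in \cite{hlmr,chjm}, and $\tau_{V(G)}(G)=\chicen(G)$. Two properties follow directly from the definition.
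\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} $\tau$ is monotone, and $\tau(U)\le|X|+\tau(U\setminus X)$ for all $U$ and $X$.
\item\label{T2} Let $d:=\tau_\F(G)$ and let $\F'$ be another family. Then $\tau_{\F'}(G)\le d+\tau_{\F'}(U)$ for some (possibly empty) set $U$ that contains no member of $\F$ and has $|N_G(U)|\le d$.
\end{enumerate}
For \ref{T2}, first carry out an optimal sequence of rounds for $\F$. Each remaining component has at most $d$ neighbours, one from each round.

\section{The Treedepth of Linearly Coloured Graphs}

\subsection{Proof Outline}

As in \cite{kun,bose}, the plan is to dispose of rare colours and then find a path that uses each remaining colour twice. The proof of Lemma~\ref{key} has four steps.
\begin{enumerate}
\item We find at most $m$ disjoint subgraphs, called cells, each containing a well-connected set $Y_i$. Any part of $G$ that has few neighbours and few vertices of $Y:=\bigcup_iY_i$ has small $\tau$.
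\item We try to choose many edges incident with each colour so that their ends are jointly well connected to $Y$. If this fails then, for some $a\ge1$, we can dispose of $a$ colours by deleting $O(a)$ vertices, and we apply induction.
\item If it succeeds, we extend some of the chosen edges to disjoint paths that end in the cells. We then modify these paths so that they define an Eulerian multigraph on the cells.
\item Inside each cell we join up the ends of the paths. The result is a single cycle that uses every colour twice, which is impossible in a linear colouring.
\end{enumerate}
The main difficulty is in the last step, where a cell with connectivity $O(t)$ has to accommodate $t$ ends. We cannot dictate which ends are joined. Instead, we let the pairing change during the construction and insist only that everything stays connected.

Section~\ref{hop_sec} gives the rerouting tool behind Steps~3 and~4, and Section~\ref{cell_sec} handles a single cell. Section~\ref{choose_sec} deals with Step~2, Section~\ref{cycle_sec} builds the cycle, and Section~\ref{find_sec} finds the cells. Section~\ref{wrap_sec} proves Lemma~\ref{key} and deduces Theorem~\ref{main}, by showing that $O(k)$ rounds of deletions shrink the largest subcubic tree by a factor of $k^{\Omega(1)}$.

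\subsection{A Hopping Lemma}\label{hop_sec}

Let $H$ be a graph and let $T\subseteq V(H)$ be a set of \defin{terminals}. Let $\Gamma$ be a multigraph, called the \defin{frame}, with $T\subseteq V(\Gamma)$. A partition of $T$ into pairs is a \defin{good pairing} if adding these pairs to $\Gamma$ as new edges gives a connected multigraph.

\begin{obs}\label{exchange}
If $xy$ and $uv$ are distinct pairs of a good pairing, then at least one of the replacements $\{xu,vy\}$ and $\{xv,uy\}$ gives a good pairing.
\end{obs}

\begin{proof}
Add all the other pairs to $\Gamma$. Each component of the result contains one of $x,y,u,v$. A way of pairing these four terminals fails exactly when no component meets both of its pairs. If both replacements fail, then the four terminals lie in different components, so $\{xy,uv\}$ fails too.
\end{proof}

A \defin{routing} $\cR$ consists of a good pairing and a set of disjoint paths in $H$, each of which joins the two terminals of a pair and contains no other terminal. The set of vertices on these paths is $V(\cR)$. A pair without a path is \defin{open}. If $x$ is in an open pair, then a \defin{tail} from $x$ is a path that starts at $x$, avoids $V(\cR)$, and contains no other terminal.

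The next lemma adapts Woodall's hopping technique \cite{woodall73}, which was applied to cycles through prescribed edges by Woodall \cite{woodall77} and by H\"aggkvist and Thomassen \cite{ht}.

\begin{lem}\label{hop}
Let $\cR$ be a routing with an open pair $xy$, and let $Z\subseteq V(H)$. Suppose that every set that separates $T$ from $Z$ and does not contain $x$ has size at least $|T|$. Then there are a routing $\cR'$ and a terminal $x'$ such that
\begin{enumerate}[label=(\roman*)]
\item the open pairs of $\cR'$ are those of $\cR$, with $xy$ replaced by $x'y$;
\item $V(\cR')\cap Z\subseteq V(\cR)$; and
\item some tail from $x'$, with respect to $\cR'$, ends in $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
For any routing, define sets $B_0\subseteq B_1\subseteq\cdots$ and $O_0\subseteq O_1\subseteq\cdots$ as follows. Let $B_0:=Z$. Let $O_i$ consist of
\begin{enumerate}[label=(\alph*)]
\item the non-terminals in $B_i$ that lie on no path of the routing, and
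\item the vertices that lie strictly between two vertices of $B_i$ on a path of the routing.
\end{enumerate}
Let $B_{i+1}:=B_i\cup O_i\cup N_H(O_i)$.

Consider $B:=\bigcup_iB_i$ and $O:=\bigcup_iO_i$ for the routing $\cR$. No terminal is in $O$. On any path from $T$ to $Z$, the last vertex outside $O$ belongs to $B$, so $B\setminus O$ separates $T$ from $Z$. This set consists of terminals from open pairs and at most two vertices from each path of $\cR$. If it did not contain $x$, its size would be less than $|T|$. Hence $x\in B$.

We can therefore choose $\cR'$ and $x'$ satisfying (i) and (ii), together with a tail $Q$ from $x'$ that ends in $B_i$, so that $i$ is minimum. From now on, $B_j$ and $O_j$ refer to $\cR'$. Suppose that $i\ge1$. No tail from $x'$ meets $B_{i-1}$, so the last vertex of $Q$ is equal or adjacent to some $z\in O_{i-1}$. If $z$ were of type (a), some tail would reach $z\in B_{i-1}$. So $z$ lies strictly between two vertices of $B_{i-1}$ on a path $L$ of $\cR'$.

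By Observation~\ref{exchange}, we can name the ends of $L$ as $u$ and $v$ so that replacing $x'y$ and $uv$ with $x'u$ and $vy$ gives a good pairing. Replace $L$ with the path that follows $Q$, steps to $z$, and follows $L$ to $u$. This gives a routing $\cR^*$ that satisfies (i), with $v$ in place of $x'$. It satisfies (ii) because $Q$ avoids $B_{i-1}\supseteq Z$. Let $B^*_j$ and $O^*_j$ be its sets. The discarded part $Q^*$ of $L$ is a tail from $v$, so it avoids $B^*_{i-1}$ by the choice of $i$.

We claim that $B_j\subseteq B^*_j$ for all $j\le i-1$. This holds for $j=0$. If it holds for some $j<i-1$, then both $Q$ and $Q^*$ avoid $B_j$. Since $Q$ avoids $B_j$, the vertices of type (a) in $O_j$ belong to $O^*_j$. Since $Q^*$ avoids $B_j$, so do those of type (b). Hence $B_{j+1}\subseteq B^*_{j+1}$, which proves the claim. But $Q^*$ contains a vertex of $B_{i-1}$, a contradiction. Thus $i=0$.
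\end{proof}

Our first application is to Step~3. Let $P_1,\ldots,P_h$ be disjoint vertex sets in a graph $H$, let $P_I:=\bigcup_{i\in I}P_i$, and let $P:=P_{[h]}$. A \defin{linkage} is a set of disjoint non-trivial paths with both ends in $P$. Its \defin{pattern} is the multigraph on $[h]$ that has an edge $ij$, possibly a loop, for each path with ends in $P_i$ and $P_j$. An \defin{ear} is a non-trivial path that meets $P$ exactly in its ends. The following lemma is proved in Appendix~\ref{euler_app}.

\begin{lem}\label{euler}
Let $1\le h\le m$. Suppose that, for each non-empty $I\subsetneq[h]$, $H$ has $130m^6$ disjoint paths from $P_I$ to $P\setminus P_I$. Let $\mathcal E$ be a non-empty set of disjoint ears, each with one marked edge, partitioned into groups of four. Then $H$ has a linkage that contains at least two marked edges from each group and whose pattern is Eulerian.
\end{lem}

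\subsection{Routing Inside One Cell}\label{cell_sec}

Fix a finite set $Y$, not necessarily contained in $V(H)$. A vertex set of $H$ is \defin{large} if it is connected and contains more than half of $Y$. Any two large sets intersect. A \defin{cover} of $S\subseteq V(H)$ is a vertex set that meets every large set that meets $S$. Let $r_H(S)$ be the minimum size of a cover of $S$, and let $\theta(H):=r_H(V(H))$. This is a version of the rank function of a tangle \cite{rs10}. The following properties are immediate.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} $r_H$ is monotone and subadditive, and $r_H(S)\le|S|$.
\item\label{R2} $\theta(H-S)\ge\theta(H)-r_H(S)$.
\item\label{R3} If $|X|<\theta(H)$, then $H-X$ has a unique large component, and $X$ covers $S$ if and only if this component avoids $S$.
\item\label{R4} If $r_H(S)\ge t$ and $r_H(S')\ge t$, then no set of size less than $t$ separates $S$ from $S'$.
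\end{enumerate}

\begin{lem}\label{router}
Suppose that $r_H(T)=|T|$ and $\theta(H)\ge5|T|$. For any frame that admits a good pairing of $T$, there is a routing in $H$ with no open pair.
\end{lem}

\begin{proof}
Let $t:=|T|$. Call a routing \defin{optimal} if it has the fewest possible open pairs, and suppose that this number is positive. A set $Z\subseteq V(H)\setminus T$ is \defin{spare} if $r_{H-Z}(T)=t$ and the paths of some optimal routing avoid $Z$. The empty set is spare, and so is every subset of a spare set. Our aim is to find a connected spare set $C$ with $r_H(C)\ge t$.

\medskip\noindent\emph{Claim.} If $Z$ is spare, $r_H(Z)<3t$, and $W\subseteq V(H-Z)$ has $r_{H-Z}(W)\ge2t$, then $Z\cup\{w\}$ is spare for some $w\in W$.
\medskip

To prove this we work in $H':=H-Z$, which has $\theta(H')>2t$ by \ref{R2}. For $|X|\le2t$, let $K(X)$ be the large component of $H'-X$. Choose a cover $X_1$ of $T$ of size $t$ so that $K_1:=K(X_1)$ is minimal. Let $X_2$ be any cover of $T$ of size $t$ and let $K_2:=K(X_2)$. The set $N_{H'}(K_1\cup K_2)$ covers $T$, so it has size at least $t$. By submodularity, $X_3:=N_{H'}(K_1\cap K_2)$ has size at most $t$. Since $K(X_1\cup X_2)\subseteq K_1\cap K_2$, we have $K(X_3)\subseteq K_1\cap K_2$. So $X_3$ covers $T$, and minimality gives $K_1\subseteq K_2$. In particular, $X_2$ avoids $K_1$.

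It follows that $r_{H'-w}(T)=t$ for every $w\in K_1$, since adding $w$ to a smaller cover would give a cover of $T$ in $H'$ of size $t$ that meets $K_1$. Next, $X_1$ covers $W\setminus K_1$, so $r_{H'}(W\cap K_1)\ge t$. By \ref{R4}, Lemma~\ref{hop} applies in $H'$ to an optimal routing and the target $W\cap K_1$. It gives an optimal routing in $H'$ with a tail that ends at some $w\in W\cap K_1$. The paths of this routing avoid $w$, and $w\notin T$. This proves the claim.

Start with $Z=\emptyset$ and apply the claim repeatedly with $W=V(H-Z)$. Each application increases $r_H(Z)$ by at most one, so some spare set has $r_H(Z)=2t$. Among all spare sets with $2t\le r_H(Z)\le3t$, choose one so that $H[Z]$ has the fewest components and, subject to this, $|Z|$ is maximum.

Suppose that $r_H(Z)<3t$. For any $X\subseteq V(H-Z)$ with $|X|<2t$, the large component of $H-X$ meets $Z$ and contains the large component of $H-Z-X$. The latter therefore meets $N_H(Z)$. So $r_{H-Z}(N_H(Z))\ge2t$, and the claim lets us add a neighbour of $Z$ to $Z$. This creates no new component, contrary to the choice of $Z$. Hence $r_H(Z)=3t$. Let $C$ be a component of $H[Z]$. The spare set $Z\setminus C$ has fewer components, so $r_H(Z\setminus C)<2t$. By \ref{R1}, $r_H(C)>t$.

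Take an optimal routing that avoids $C$, and an open pair $xy$. By \ref{R4} and Lemma~\ref{hop}, we get an optimal routing that avoids $C$, with an open pair $x'y$ and a tail $Q$ from $x'$ to $C$. The set $C':=C\cup V(Q)$ is connected, avoids the paths of this routing, and contains no terminal except $x'$. Apply Lemma~\ref{hop} again, with target $C'$ and with $y$ in the role of $x$. We get an optimal routing that avoids $C'$, with an open pair $x'y'$ and a tail from $y'$ to $C'$. This tail extends through $C'$ to a path from $y'$ to $x'$, which contradicts optimality.
\end{proof}

\subsection{Choosing Edges of Every Colour}\label{choose_sec}

A \defin{separation} of $G$ is a pair $(A,B)$ with $A\cup B=V(G)$ and no edge between $A\setminus B$ and $B\setminus A$. Write $(A,B)\le(A',B')$ if $A\subseteq A'$ and $B\supseteq B'$. Separations form a lattice, with join $(A\cup A',B\cap B')$ and meet $(A\cap A',B\cup B')$. For $Y\subseteq V(G)$ and an integer $p\ge1$, define
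\[
\cost(A,B):=|A\cap B|+|Y\setminus B|/p\quad\text{and}\quad f_{Y,p}(S):=\min\{\cost(A,B):S\subseteq A\}\enspace.
\]
Any two separations satisfy
\begin{equation}\label{modular}
\cost(\sigma\vee\sigma')+\cost(\sigma\wedge\sigma')=\cost(\sigma)+\cost(\sigma')\enspace,
\end{equation}
so $f_{Y,p}$ is submodular. It is also monotone, and $0\le f_{Y,p}(S)\le|S|$. The value $f_{Y,1}(S)$ is the minimum size of a set that separates $S$ from $Y$. In general, give each vertex capacity $p$ and let each vertex of $Y$ absorb one unit of flow. The integral Max-Flow Min-Cut Theorem then gives the following.

\begin{obs}\label{flow}
If $f_{Y,p}(S)=|S|$, then there is a family of paths, $p$ from each vertex of $S$, that end at distinct vertices of $Y$ and use each vertex of $G$ at most $p$ times in total.
\end{obs}

For the rest of this subsection, let $f:=f_{Y,p}$. Where Bose et al.\ use Hall's Theorem, we have to select both ends of an edge at once. For this we adapt the alternating-tree argument of Haxell \cite{haxell} to submodular functions.

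\begin{lem}\label{select}
For any $E_1,\ldots,E_n\subseteq E(G)$, at least one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item there are edges $e_j\in E_j$, for $j\in[n]$, with $f(e_1\cup\cdots\cup e_n)=2n$;
\item there are a non-empty $J\subseteq[n]$ and a set $S\subseteq V(G)$ with $|S|\le4|J|$ such that $f(e\mid S)<2$ for every $e\in\bigcup_{j\in J}E_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that both fail. By induction on $n$, there are edges $e_j\in E_j$, for $j<n$, whose union $M$ has $f(M)=2(n-1)$. These edges are disjoint. Given further edges $x_1,\ldots,x_\ell$, define, for $0\le i\le\ell$,
\[
S_i:=x_1\cup\cdots\cup x_i,\qquad J_i:=\{j<n:f(e_j\mid(M\setminus e_j)\cup S_i)<2\},\qquad M_i:=\bigcup_{j\in J_i}e_j\enspace.
\]
By submodularity, $\emptyset=J_0\subseteq J_1\subseteq\cdots$ and
\begin{equation}\label{blocking}
f(M\cup S_i)=f(M_i\cup S_i)+2(n-1-|J_i|)\enspace.
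\end{equation}
Let $d_i:=f(x_i\mid M\cup S_{i-1})$. Call $x_1,\ldots,x_\ell$ \defin{valid} if $d_i<2$ for all $i<\ell$ and, for all $i\le\ell$,
\[
x_i\in E_j\text{ for some }j\in J_{i-1}\cup\{n\}\qquad\text{and}\qquad f(x_i\mid M_{i-1}\cup S_{i-1})=2\enspace.
\]
In a valid sequence, \eqref{blocking} shows that $d_i<2$ implies $J_i\ne J_{i-1}$, so $\ell\le n$. Choose $e_1,\ldots,e_{n-1}$ and a valid sequence so that $(d_1,\ldots,d_\ell)$ is lexicographically maximum, where a sequence is greater than its proper prefixes.

If $\ell=0$ or $d_\ell<2$, then $\ell\le|J_\ell|$. Since the sequence cannot be extended, (ii) holds with $J:=J_\ell\cup\{n\}$ and $S:=M_\ell\cup S_\ell$. So $d_\ell=2$. If $x_\ell\in E_n$, then (i) holds. Thus $x_\ell\in E_j$ for some $j\in J_i\setminus J_{i-1}$ with $1\le i<\ell$.

Replace $e_j$ with $x_\ell$. For $g<i$, each of $e_j$ and $x_\ell$ increases $f$ by exactly $2$ when added to any subset of $(M\setminus e_j)\cup S_g$. So the replacement changes none of $f(M\cup S_g)$, $J_g$, and $M_g$. However, it increases $f(M\cup S_i)$, because $j\in J_i$ and $d_\ell=2$. Therefore $x_1,\ldots,x_i$ is still valid, $d_1,\ldots,d_{i-1}$ are unchanged, and $d_i$ has increased. This is a contradiction.
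\end{proof}

The next lemma expresses outcome (ii) in terms of cut vertices.

\begin{lem}\label{cutvertex}
For every $S\subseteq V(G)$ there is a set $X\subseteq V(G)$ with $|X|\le9^p|S|$ and the following property. For each edge $e$ with $f(e\mid S)<2$, there is a set $X_e$ of at most one vertex such that any component of $G-(X\cup X_e)$ that meets $e$ contains at most $p(9^p|S|+2)$ vertices of $Y$.
\end{lem}

\begin{proof}
A \defin{closure} of a separation $\sigma$ is a maximal element among the cheapest separations $\sigma'\ge\sigma$. Any separation strictly above a closure costs at least $1/p$ more than that closure. We define separations $\sigma_j=(A_j,B_j)$ and write $X_j:=A_j\cap B_j$. Let $\sigma_0$ be a closure of $(S,V(G))$, so that $\cost(\sigma_0)=f(S)\le|S|$. Given $\sigma_j$, choose for each $v\in X_j$ a separation $(A,B)\ge\sigma_j$ with $v\notin B$ and cost less than $\cost(\sigma_j)+2$, if there is one. Let $\sigma_{j+1}$ be a closure of the join of $\sigma_j$ and the chosen separations. By \eqref{modular}, each chosen separation adds at most $2$ to the cost of this join, so $\cost(\sigma_{j+1})\le3\cost(\sigma_j)$. Hence $X:=X_0\cup\cdots\cup X_{2p-1}$ has size at most $9^p|S|$.

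Let $f(e\mid S)<2$. Let $\rho_j$ be a cheapest separation with $\rho_j\ge\sigma_j$ whose first set contains $e$, and let $\delta_j:=\cost(\rho_j)-\cost(\sigma_j)\ge0$. Joining $\sigma_0$ with a separation that attains $f(S\cup e)$ shows that $\delta_0<2$.

Suppose that $\delta_j<2$ and that the second set of $\rho_j$ misses some $v\in X_j$. Then a separation was chosen for $v$, so $v\notin B_{j+1}$ and $\rho_j\wedge\sigma_{j+1}>\sigma_j$. By \eqref{modular},
\[
\delta_{j+1}\le\cost(\rho_j\vee\sigma_{j+1})-\cost(\sigma_{j+1})=\cost(\rho_j)-\cost(\rho_j\wedge\sigma_{j+1})\le\delta_j-1/p\enspace.
\]
This cannot happen $2p$ times in succession. So, for some $j<2p$, we have $\delta_j<2$ and $\rho_j=(A,B)$ with $X_j\subseteq A\cap B$. Then $X_e:=(A\cap B)\setminus X_j$ has size at most $\delta_j<2$. Any component of $G-(X\cup X_e)$ that meets $e$ lies in $A\setminus B$, and so has at most $p\cost(\rho_j)\le p(9^p|S|+2)$ vertices of $Y$.
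\end{proof}

\subsection{Finding a Cycle Through the Chosen Edges}\label{cycle_sec}

Fix an integer $m\ge1$ and set
\[ q:=10^9m^9,\qquad\gamma:=1/14400,\qquad D:=2\cdot49\cdot16/\gamma\enspace. \]
A \defin{cell system} in $G$ consists of disjoint induced subgraphs $G_1,\ldots,G_h$, where $1\le h\le m$, and sets $Y_i\subseteq V(G_i)$ with union $Y$, such that the following hold for all $i,j\in[h]$.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} Every edge with exactly one end in $G_i$ has an end in $Y$.
\item\label{C2} For every $X\subseteq V(G_i)$ with $3|X|<|Y_i|$, some component of $G_i-X$ contains all but at most $3|X|$ vertices of $Y_i$.
\item\label{C3} $|Y_i|\ge q$, and $G$ has $q$ disjoint paths from $Y_i$ to $Y_j$.
\end{enumerate}
In the \defin{cell} $G_i$ and its subgraphs, large sets are defined with respect to $Y_i$. By \ref{C2}, $\theta(G_i)\ge|Y_i|/6$.

\begin{lem}\label{cycle}
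Let $G$ have a cell system, and let $M$ be a non-empty matching with $f_{Y,16}(V(M))=|V(M)|$ that is partitioned into groups of $D$ edges. Then $G$ has a cycle that contains at least two edges from each group.
\end{lem}

\begin{proof}
We first pass to a subgraph in which few edges leave the cells. There we set aside the parts of the cells in which Lemma~\ref{router} will be used.

\medskip\noindent\emph{Sampling.}
Take the paths given by Observation~\ref{flow} for $V(M)$. Cut each one short at its sixteenth vertex in $Y$, if it has that many. Choose $49$ edges uniformly at random from each group, independently for different groups. Let $M'$ be the set of chosen edges and let $\mathcal Q$ be the family of paths that start in $V(M')$.

Let $\xi_i$ be the number of incidences between paths in $\mathcal Q$ and vertices in $Y_i$. Its mean is at most $(49/D)\cdot16|Y_i|=\gamma|Y_i|/2$. Each group contributes at most $98\cdot16^2=25088$ to $\xi_i$, so its variance is at most $25088\gamma|Y_i|/2$. By Chebyshev's Inequality, the probability that $\xi_i>\gamma|Y_i|$ is at most $50176/(\gamma q)<1/m$. Fix a choice with $\xi_i\le\gamma|Y_i|$ for all $i$.

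\medskip\noindent\emph{Connecting the cells.}
Let $s:=520m^6$. Say that distinct $i,j\in[h]$ are adjacent if there are $2ms$ disjoint paths from $Y_i$ to $Y_j$ with no internal vertex in $Y$. Since $q\ge m^2\cdot2ms$, \ref{C3} shows that some adjacent pair crosses each bipartition of $[h]$. So this graph on $[h]$ has a spanning tree. For each edge of the tree, greedily choose $s$ of its $2ms$ paths so that all the chosen paths have distinct ends. Call these paths \defin{connectors}.

Let $G'$ be the union of the cells, $M'$, the paths in $\mathcal Q$, and the connectors. Let $Y^*$ be the set of vertices of $Y$ that lie on a connector or on a path in $\mathcal Q$. Then
\begin{equation}\label{sparse}
|Y^*\cap Y_i|\le\gamma|Y_i|+ms\le2\gamma|Y_i|\enspace.
\end{equation}
An edge of $G'$ is \defin{external} if it has exactly one end in some cell. By \ref{C1}, each external edge has an end in $Y^*$. Each vertex of $Y^*$ is incident with at most $32+1+1=34$ external edges.

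\medskip\noindent\emph{Cores.}
Let $Q_i$ be the set of vertices of $G_i$ that are in $V(M')$ or are incident with an external edge. Call $i$ \defin{active} if $r_{G_i}(Q_i)\le|Y_i|/36$. For active $i$, let $P_i$ be a minimum cover of $Q_i$ in $G_i$, and let the \defin{core} $K_i$ be the large component of $G_i-P_i$. Since $K_i$ avoids $Q_i$, it avoids $V(M')$ and satisfies $N_{G'}(K_i)\subseteq P_i$. Let $P$ be the union of the sets $P_i$.

For any $T\subseteq P_i$, the graph $H:=G_i[K_i\cup T]$ satisfies
\begin{equation}\label{core}
\theta(H)\ge5|T|\qquad\text{and}\qquad r_H(T)=|T|\enspace.
\end{equation}
Indeed, $\theta(H)\ge\theta(G_i)-|P_i|\ge5|P_i|$. Now let $X\subseteq V(H)$ with $|X|<|T|$. The set $X':=X\cup(P_i\setminus T)$ is too small to cover $Q_i$. So the large component of $G_i-X'$ meets $Q_i$, and hence meets $P_i$. It also contains the large component of $G_i-(X\cup P_i)$, which lies in $K_i$. Extend this last set by a shortest path to $P_i$ in $G_i-X'$. The result is a large set of $H-X$ that meets $T$, which proves \eqref{core}.

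\medskip\noindent\emph{Reaching the cores.}
Let $g:=f_{P,1}$, computed in $G'$. We claim that
\begin{equation}\label{twothirds}
g(S)\ge\tfrac23|S|\qquad\text{for every }S\subseteq V(M')\enspace.
\end{equation}
Let $X$ separate $S$ from $P$ in $G'$, and let $U$ be the union of the components of $G'-X$ that meet $S$. Then $U$ avoids $P$ and every core. Set
\[ x:=|X|,\quad x_i:=|X\cap V(G_i)|,\quad u:=|U\cap Y^*|,\quad t:=|V(M')\cap(U\cup X)|\ge|S|\enspace. \]
Of the $16t$ paths in $\mathcal Q$ that start in $U\cup X$, at most $16x$ meet $X$. The others lie in $U$. Among these, at most $u$ were not cut short, since such paths have distinct last vertices. At most $u$ were cut short, since each such path has $16$ vertices in $Y^*$ and each vertex is on at most $16$ paths. Thus
\begin{equation}\label{tbound}
t\le x+u/8\enspace.
\end{equation}

Let $J$ be the set of indices $i$ with $|U\cap Y^*\cap Y_i|>3x_i$, and let $i\in J$. By \eqref{sparse}, $x_i<\gamma|Y_i|$. By \ref{C2}, the large component $K$ of $G_i-X$ meets $U$, and so lies in $U$. Since $U$ avoids the cores, $i$ is not active. As $(X\cap V(G_i))\cup(Q_i\cap K)$ covers $Q_i$, we get
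\[ |Q_i\cap U|\ge|Y_i|/36-\gamma|Y_i|\ge|Y_i|/40\enspace. \]
Each vertex of $Q_i\cap U$ is in $V(M')$, or is an end of an external edge that meets $Y^*\cap(U\cup X)$. So $\sum_i|Q_i\cap U|\le t+35(u+x)\le36(u+x)$, by \eqref{tbound}. Together with \eqref{sparse}, this gives
\[
u\le3x+2\gamma\sum_{i\in J}|Y_i|\le3x+2\gamma\cdot40\cdot36(u+x)=3x+(u+x)/5\enspace.
\]
Hence $u\le4x$, and \eqref{tbound} gives $t\le3x/2$. This proves \eqref{twothirds}. In particular, some index is active.

Apply Lemma~\ref{select} to $g$, with four copies of each group of $M'$. Suppose that outcome (ii) holds, with a set $S$ and with $a\ge1$ distinct groups involved. Then $|S|\le16a$. Since $g$ is integral, each of the $49a$ edges $e$ in these groups has $g(e\mid S)\le1$. So the set $S'$ of their $98a$ ends has $g(S')\le16a+49a<\frac23\cdot98a$, contrary to \eqref{twothirds}. Therefore outcome (i) holds, and there are four edges from each group whose ends are joined to $P$ by disjoint paths. Stop each path at its first vertex in $P$. This extends the edges, which we mark, to disjoint ears in $G'':=G'-\bigcup_iK_i$.

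\medskip\noindent\emph{Closing the cycle.}
Let $X\subseteq V(G')$ with $|X|<s/4$, and let $ij$ be an edge of the spanning tree. At most $|X|$ of its $s$ connectors meet $X$. By \ref{C2}, at most $3|X|$ have an end outside the large components of $G_i-X$ and $G_j-X$. So the large components of all the graphs $G_i-X$ lie in one component of $G'-X$, and this component meets every core. Hence any two cores are joined by $s/4=130m^6$ disjoint paths in $G'$. For each non-empty proper subset $I$ of the active indices, suitable subpaths give $130m^6$ disjoint paths from $P_I$ to $P\setminus P_I$ in $G''$.

By Lemma~\ref{euler}, $G''$ has a linkage that contains two edges from each group and whose pattern on the active indices is Eulerian. Let $T_i$ be the set of ends of its paths in $P_i$. Take the union of these paths and, for each active $i$, add a new vertex $z_i$ adjacent to $T_i$. The resulting multigraph $\Gamma$ is Eulerian.

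We eliminate the vertices $z_i$ one at a time. The passages of an Euler tour through $z_i$ define a good pairing of $T_i$ for the frame $\Gamma-z_i$. By \eqref{core} and Lemma~\ref{router}, we can replace $z_i$ with disjoint paths in $G_i[K_i\cup T_i]$ that pair up $T_i$, so that $\Gamma$ stays Eulerian. At the end, $\Gamma$ is connected and $2$-regular and has at least four vertices. It is the required cycle.
\end{proof}

\subsection{Finding the Cells}\label{find_sec}

Given a family $\F$ of connected sets in $G$, define $\psi(U):=\tau(U)-12q\,\nu(U)$.

\begin{lem}\label{cells}
Suppose that $\nu(G)\le m$, that $\psi(G)>0$, and that $G-X$ has at most one heavy component whenever $|X|<q$. Then $G$ has a cell system such that, for every $U\subseteq V(G)$,
\begin{equation}\label{cheap}
\tau(U)\le2|U\cap Y|+|N_G(U)|+12qm\enspace.
\end{equation}
\end{lem}

\begin{proof}
Let $H_1:=G$. As long as some $R\subseteq V(H_i)$ has $\psi(R)>|N_{H_i}(R)|$, let $R_i$ be a minimal such set and define
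\[ Y'_i:=N_{H_i}(R_i),\qquad G_i:=G[R_i\cup Y'_i],\qquad H_{i+1}:=H_i-V(G_i)\enspace. \]
The sets $R_i$ are disjoint and heavy, so this produces $h$ subgraphs with $1\le h\le m$.

Fix $i$ and $X\subseteq V(G_i)$. By \ref{T1}, $G[R_i\setminus X]$ has a component $R'$ with $\tau(R')\ge\tau(R_i)-|X|$. Let $K$ be the component of $G_i-X$ that contains $R'$. (If $R_i\subseteq X$, take $R'=K=\emptyset$.) The minimality of $R_i$ gives $\psi(R')-|N_{H_i}(R')|\le\psi(R_i)-|Y'_i|$. Since $N_{H_i}(R')\subseteq X\cup(Y'_i\cap K)$, it follows that
\begin{equation}\label{linked}
|Y'_i\setminus K|+12q\,(\nu(R_i)-\nu(R'))\le2|X|\enspace.
\end{equation}

The set $Y_i'$ may be too small, so we enlarge it. Let $\mathcal B$ be the family of connected sets $R\subseteq R_i$ with $\nu(R)=\nu(R_i)$. Any two of them intersect. By \eqref{linked}, $R'\in\mathcal B$ whenever $|X|<6q$. So a minimum set $W\subseteq R_i$ that meets every member of $\mathcal B$ has $|W|\ge6q$. Moreover, if $|X|<6q$, then $(W\cap R')\cup X$ also meets every member of $\mathcal B$, so $|W\setminus K|\le|X|$. Choose $W_i\subseteq W$ of size $6q$ and let $Y_i:=Y'_i\cup W_i$. Then $|W_i\setminus K|\le|X|$ for every $X$, and \ref{C2} follows from \eqref{linked}.

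Every edge between $G_i$ and $H_{i+1}$ has an end in $Y'_i$, which gives \ref{C1}. If $X\subseteq V(G)$ and $|X|<q$, then each $G_i-X$ has a heavy component that meets $Y_i$. These components all lie in the same component of $G-X$, so \ref{C3} follows from Menger's Theorem.

Finally, let $C$ be a component of $G[U\setminus Y]$. It is either a proper subset of some $R_i$ or a subset of $V(H_{h+1})$. In both cases $\psi(C)\le|N_G(C)|\le|U\cap Y|+|N_G(U)|$. Now \eqref{cheap} follows from \ref{T1}.
\end{proof}

\subsection{Wrapping Up}\label{wrap_sec}

\begin{proof}[Proof of Lemma~\ref{key}]
Let $c:=16(4D\cdot9^{16}+2)$ and $b:=3ck+12qm+2$. We show that
\[ \psi(G)\le cj+b \]
whenever $\nu_\F(G)\le m$ and $G$ has a linear colouring that uses $j\le k$ colours. This suffices because $qm\in O(m^{10})$. Consider a counterexample $(G,\F)$ with as few vertices as possible.

Suppose that $|X|<q$ and $G-X$ has two heavy components. Then every component $C$ of $G-X$ has $\nu(C)<\nu(G)$. By \ref{T1}, one of them has $\psi(C)>\psi(G)$, and it is a smaller counterexample. So Lemma~\ref{cells} applies, and we fix the cell system it provides.

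For each colour $\alpha$ in use, let $E_\alpha$ be the set of edges that have an end of colour $\alpha$. Apply Lemma~\ref{select} to $f_{Y,16}$, with $D$ copies of each $E_\alpha$. In outcome (i), Lemma~\ref{cycle} gives a cycle on which every colour appears at least twice. A spanning path of this cycle has no centre, which is impossible.

So outcome (ii) holds. It involves a non-empty set $A$ of colours and a set $S$ with $|S|\le4D|A|$. Lemma~\ref{cutvertex} gives a set $X$ with $|X|\le c|A|$, and sets $X_e$. By \eqref{cheap}, for each $\alpha\in A$ and $e\in E_\alpha$,
\begin{equation}\label{pendant}
\tau(C)\le3c|A|+1+12qm<b\quad\text{for any component $C$ of $G-(X\cup X_e)$ that meets $e$.}
\end{equation}

Choose a connected set $U\subseteq V(G)\setminus X$ that maximizes $\psi(U)$. By \ref{T1},
\begin{equation}\label{remaining}
\tau(U)\ge\psi(U)\ge\psi(G)-|X|>c(j-|A|)+b\enspace.
\end{equation}
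For each $v\in U$, some component $U_v$ of $G[U]-v$ has $\tau(U_v)\ge\tau(U)-1\ge b$. The choice of $U$ forces $\nu(U_v)=\nu(U)$, so $U_v$ is the only heavy component of $G[U]-v$. In the block--cut tree of $G[U]$, direct the edge between a cut vertex $v$ and a block $L$ towards $L$ if $L\setminus\{v\}\subseteq U_v$, and towards $v$ otherwise. No cut vertex is a sink, so some block $L$ is a sink. Each component of $G[U\setminus L]$ is attached to a single vertex of $L$ and is not heavy. Hence every member of $\F$ contained in $U$ meets $L$, and $L\setminus\{v\}\subseteq U_v$ for every $v\in U$.

It follows from \eqref{pendant} that no edge of $G[L]$ belongs to $E_\alpha$ for any $\alpha\in A$. Since $|L|\ge2$, the graph $G[L]$ uses at most $j-|A|$ colours.

Let $\F':=\{F\cap L:F\in\F,\ F\subseteq U\}$. Since $L$ is a block, this is a family of connected sets in $G[L]$. Two members of $\F$ in $U$ that are disjoint within $L$ are disjoint, so $\nu_{\F'}(L)\le\nu_\F(U)$. For $W\subseteq L$, let $\widehat W$ consist of $W$ and the components of $G[U\setminus L]$ attached to $W$. For $v\in W$, deleting $v$ from $\widehat W$ leaves $\widehat{W\setminus\{v\}}$ and some components that are not heavy. Induction on $|W|$ therefore gives $\tau_\F(\widehat W)\le\tau_{\F'}(W)$. In particular, $\tau_{\F'}(L)\ge\tau_\F(U)$. By \eqref{remaining}, $(G[L],\F')$ is a smaller counterexample.
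\end{proof}

\begin{proof}[Proof of Corollary~\ref{twcor}]
Let $W\subseteq V(G)$ and let $\F$ consist of the connected sets that contain more than half of $W$. No two of these are disjoint, so $\tau_\F(G)\in O(\chilin(G))$ by Lemma~\ref{key}. In each round at most one component is heavy. So there is a set $X$ of size $\tau_\F(G)$ such that no component of $G-X$ contains more than half of $W$. A graph that has such a separator of size at most $a$ for every $W$ has treewidth $O(a)$ \cite{rs2}.
\end{proof}

To deduce Theorem~\ref{main} we measure progress using subcubic trees, in the spirit of \cite{kr,cnp}. For $S\subseteq V(G)$, let $\lambda(G,S)$ be the maximum number of vertices of $S$ in a subcubic tree that is a subgraph of $G$, and let $\lambda(G):=\lambda(G,V(G))$.

\begin{obs}\label{join}
If a connected graph contains two disjoint subcubic trees then, for any set $S$, it contains a subcubic tree that includes at least two thirds of the vertices of $S$ in each.
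\end{obs}

\begin{proof}
Join the trees by a shortest path. If an end of this path has degree $3$ in its tree, discard the branch at that vertex that has the fewest vertices of $S$.
\end{proof}

The next lemma is a simple relative of the bounds on focused treedepth in \cite{hlmr,chjm}.

\begin{lem}\label{focused}
For every graph $G$ and every $S\subseteq V(G)$, $\tau_S(G)\le4\lambda(G,S)$.
\end{lem}

\begin{proof}
We use induction on $\lambda:=\lambda(G,S)$, and may assume that $G$ is connected and $\lambda\ge1$. Let $R$ be a minimal subcubic tree with $\lambda$ vertices in $S$. Let $X$ consist of the vertices of $R$ that are in $S$ or have degree $3$ in $R$. All leaves of $R$ are in $S$, so $|X|\le2\lambda$. Let $C$ be a component of $G-X$. If $C$ meets $R$ then it avoids $S$, since otherwise we could extend $R$ by a path in $C$. If $C$ avoids $R$, then $\lambda':=\lambda(G[C],S\cap C)$ satisfies $\frac23(\lambda+\lambda')\le\lambda$ by Observation~\ref{join}, so $\lambda'\le\lambda/2$. By induction, $\tau_S(G)\le2\lambda+4(\lambda/2)=4\lambda$.
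\end{proof}

\begin{lem}\label{shrink}
Let $\ell\ge1$ be an integer and let $G$ be a non-empty graph with $\chilin(G)\le k$. Then $G$ has a (possibly empty) induced subgraph $G'$ with $\lambda(G')\le(3/4)^\ell\lambda(G)$ and $\chicen(G)\le\chicen(G')+O(k+12^{10\ell})$.
\end{lem}

\begin{proof}
Let $a:=(3/4)^\ell\lambda(G)$ and let $\F$ consist of the vertex sets of the subcubic trees in $G$ with more than $a$ vertices. By \ref{T2}, it suffices to show that $\tau_\F(G)\in O(k+12^{10\ell})$. Let $\mathcal T$ be a largest collection of disjoint such trees, and let $S$ contain one vertex from each.

We claim that any tree $R$ of maximum degree at most $6$ that contains $12^j$ trees from $\mathcal T$ contains a subcubic tree with more than $(4/3)^ja$ vertices. This is clear for $j=0$. For $j\ge1$, choose $v\in V(R)$ so that each component of $R-v$ contains at most half of the $12^j$ corresponding vertices of $S$. There are at most six components, and at most one of the trees contains $v$. So two of the components each contain at least $(12^j/2-1)/5\ge12^{j-1}$ of the trees. The claim follows from induction and Observation~\ref{join}.

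Suppose that some subcubic tree contains $12^\ell$ vertices of $S$. Its union with the corresponding trees from $\mathcal T$ is connected and has maximum degree at most $6$. This union has a spanning tree that contains those $12^\ell$ trees. The claim then gives a subcubic tree with more than $\lambda(G)$ vertices, which is absurd. By Lemma~\ref{focused}, therefore, $\tau_S(G)\le m:=4\cdot12^\ell$.

By \ref{T2}, $\tau_\F(G)\le m+\tau_\F(U)$ for some $U$ with $U\cap S=\emptyset$ and $|N_G(U)|\le m$. Every tree in $\mathcal T$ that meets $U$ also meets $N_G(U)$, so there are at most $m$ such trees. Since $\mathcal T$ is a largest collection, $\nu_\F(U)\le m$. Lemma~\ref{key}, applied to $G[U]$, gives $\tau_\F(U)\in O(k+m^{10})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\ell:=\lceil(\log_{12}k)/10\rceil$, so that $12^{10\ell}\in O(k)$. Applying Lemma~\ref{shrink} repeatedly, we reach the empty graph after $O(1+\log\lambda(G)/\log k)$ steps. Therefore
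\[ \chicen(G)\in O\left(k+\frac{k\log\lambda(G)}{\log k}\right)\enspace. \]
Clearly $\lambda(G)\le n$, which gives the second bound. A subcubic tree of treedepth $d$ has at most $(3^d-1)/2$ vertices. So Theorem~\ref{trees} implies that $\lambda(G)\le3^{k\log_23}\le6^k$, which gives the first.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{euler}}\label{euler_app}

We first make the pattern Eulerian by adding artificial edges, and then remove these one at a time.

Each group is initially \defin{fresh}, and may later be declared \defin{spent}. An ear of $\mathcal E$ is fresh if its group is. The \defin{type} of an ear with ends in $P_i$ and $P_j$ is the unordered pair $ij$. Whenever there is exactly one fresh ear of some type, we declare its group spent. This happens at most once for each type, so at most $m^2$ times. It ensures that, at the start of each step below, every fresh ear has a \defin{twin}, that is, another fresh ear of the same type.

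A \defin{scheme} is a pair $(\cL,F)$ in which
\begin{itemize}
\item $\cL$ is a linkage that includes every fresh ear and contains at least two marked edges from each group; and
\item $F$ is a multiset of edges on $[h]$ whose addition makes the pattern of $\cL$ Eulerian.
\end{itemize}
The paths of $\cL$ other than fresh ears are \defin{old}. A scheme remains a scheme when a group is spent. For the first scheme, take $\cL=\mathcal E$ and let $F$ contain one or two copies of each edge $\{i,i+1\}$, as parity requires. Then $|F|\le2m$. We need a scheme with $F=\emptyset$.

Given a scheme $(\cL,F)$, we remove an edge $i_0j_0$ from $F$ as follows. For $i\in[h]$, let $F_i$ be obtained from $F$ by replacing $i_0j_0$ with $ij_0$. We maintain a set $I$, initially $\{i_0\}$, and a scheme $(\cL_i,F_i)$ for each $i\in I$. Each \defin{step} adds one index to $I$. Once $j_0\in I$, we delete the loop $j_0j_0$ from $F_{j_0}$ and continue with the resulting scheme.

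There are at most $2m^2$ steps altogether. Each step will spend at most two groups, and will bring into use at most two vertices of $P$ that are not ends of ears in $\mathcal E$. So at most $5m^2$ groups are ever spent. Consequently, the old paths of each of our schemes contain at most $20m^2$ marked edges and at most $44m^2$ vertices of $P$. It remains to describe a step. There are two cases.

\medskip\noindent\emph{Case 1: Some fresh ear has type $ij$ with $i\in I$ and $j\notin I$.}
Delete this ear from $\cL_i$ to get $\cL_j$, and spend its group. Replacing $F_i$ with $F_j$ restores the parities, and the twin of the ear preserves connectivity. So $(\cL_j,F_j)$ is a scheme.

\medskip\noindent\emph{Case 2: There is no such ear.}
Let $V_1$ consist of $P_I$ and the vertices of the fresh ears with ends in $P_I$. Define $V_2$ in the same way from $P\setminus P_I$. These sets are disjoint. Give each vertex on a fresh ear the type of that ear, and give each other vertex of each set $P_i$ the type $ii$. There are $130m^6$ disjoint paths from $V_1$ to $V_2$ with no internal vertex in $V_1\cup V_2$. At least $130m^2$ of them start at vertices of a common type $ii'$ and end at vertices of a common type $jj'$. Here $i,i'\in I$ and $j,j'\notin I$. The old paths of $\cL_i$ meet $V_1\cup V_2$ only in $P$. So at least $86m^2$ of our paths have neither end on an old path of $\cL_i$. Call these \defin{links}.

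Take the pattern of $\cL_i$ and add $F_j$ and a new edge $i'j'$. If $i\ne i'$, delete the edge of one fresh ear of type $ii'$. If $j\ne j'$, delete the edge of one fresh ear of type $jj'$. The resulting multigraph $\Pi$ has even degrees. Because of the twins, it still connects $i$ to $i'$ and $j'$ to $j$, and hence $i$ to $j_0$. So $\Pi$ is Eulerian. We use Lemma~\ref{hop} to realize the new edge.

Delete the marked edges from the old paths of $\cL_i$, and call the non-trivial paths that remain \defin{pieces}. Let $T$ consist of the ends of the pieces and two new vertices $x$ and $y$. Then $|T|\le40m^2+44m^2+2\le86m^2$. Let $H^*$ be the union of the pieces and the links, together with $x$ and $y$, where $x$ is adjacent to the first vertex of each link and $y$ is isolated.

To define the frame $\Gamma$, start with $\Pi$. Replace the edge of each old path with the path itself, joining its two ends to the corresponding elements of $[h]$. Replace the new edge with the path $i',x,y,j'$. Then delete the edge $xy$ and all edges and internal vertices of the pieces. The graphs $\Gamma$ and $H^*$ share only the terminals, and the pieces form a routing whose only open pair is $xy$.

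Let $Z$ be the set of last vertices of the links. Any set of fewer than $|T|$ vertices misses some link, so it cannot separate $T$ from $Z$ unless it contains $x$. Lemma~\ref{hop} therefore gives a routing whose only open pair is $x'y$, and a tail from $x'$ to some $b\in Z$. Add the paths of this routing, the tail, and an edge $by$ to $\Gamma$. The result is connected. Each element of $[h]$ has the same degree as in $\Pi$, and every other vertex has degree $2$. So deleting $[h]$ leaves disjoint paths, and these contain all the marked edges of the old paths.

In $H^*$, the last vertex of each link has degree $1$, and the first vertex has degree $2$ and is adjacent to $x$. So the only ends of links used by the new paths are $b$ and the vertex $a$ that follows $x$. Delete $x$ and $y$. If $a$ lies on a fresh ear, extend its path along that ear to an end in $P_{i'}$, discard the rest of the ear, and spend its group. Otherwise $a\in P_{i'}$ already. Do the same at $b$, using $P_{j'}$.

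Let $\cL_j$ consist of the resulting paths and all the other ears that were fresh at the start of the step. Only the two affected ears can lose their marked edges, and their groups had four marked edges before the step. Up to loops, the pattern of $\cL_j$ together with $F_j$ is obtained from the connected multigraph above by suppressing the vertices outside $[h]$, so it is Eulerian. Thus $(\cL_j,F_j)$ is a scheme, and we add $j$ to $I$. \qed

\end{document}
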